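\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}{Conjecture}[section]
\newcommand{\UU}{\mathcal{U}}

\title{\bf Proof of Wegner's Conjecture for Large Maximum Degree\\ via Edge-Colorings of Multigraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a graph $G$ of maximum degree $\Delta$, let $\chi(G^2)$ be the least number of colors in a vertex-coloring of $G$ in which vertices at distance one or two receive different colors. In 1977 Wegner conjectured that $\chi(G^2)\le\lfloor 3\Delta/2\rfloor+1$ for every planar graph with $\Delta\ge 8$. We prove this conjecture for all sufficiently large $\Delta$, with the same bound on every fixed surface. We derive it from a theorem of Goldberg-Seymour type: if $G$ has no $K_{3,t}$ minor, with $t$ fixed, then
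\[\chi(G^2)\le\max\left\{\tfrac54\Delta+O(\Delta^{2/3}),\ \omega(G^2)\right\},\]
where $\omega$ denotes the clique number. The coefficient $5/4$ is best possible. The same argument proves Borodin's cyclic coloring conjecture of 1984 for all sufficiently large maximum face sizes. It also shows that $\chi(G^2)$ exceeds its fractional relaxation by only $O(\Delta^{2/3})$.
\end{abstract}

\section{Introduction}

Given a graph $G$, the {\em square} $G^2$ is the graph on $V(G)$ in which two vertices are adjacent if their distance in $G$ is one or two. Coloring squares includes edge-coloring multigraphs as a subproblem. Indeed, if $G$ arises from a multigraph $M$ by subdividing each edge once, then the new vertices induce the line graph of $M$ in $G^2$.

The chromatic index $\chi'(M)$ of a multigraph is now well understood. Let $\Delta(M)$ be the maximum degree of $M$. Let $\Gamma(M)$ be its {\em density}, the maximum of $2|E(M[W])|/(|W|-1)$ over all vertex sets $W$ of odd size at least three. Shannon \cite{Sh} showed that $\chi'(M)\le\lfloor3\Delta(M)/2\rfloor$. Goldberg \cite{G73} and Andersen \cite{An} refined this to
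\[\chi'(M)\le\max\{(5\Delta(M)+2)/4,\ \lceil\Gamma(M)\rceil\}.\]
The final form was conjectured by Goldberg \cite{G73} and Seymour \cite{Se}, and proved by Chen, Jing, and Zang \cite{CJZ}.

\begin{theorem}[\cite{CJZ}]\label{GS}
If $M$ is a loopless multigraph, then $\chi'(M)\le\max\{\Delta(M)+1,\lceil\Gamma(M)\rceil\}$.
\end{theorem}

How much of this theory extends to squares? For planar graphs, even the counterpart of Shannon's bound is a long-standing problem, posed by Wegner \cite{W} in 1977.

\begin{conjecture}\label{Weg}
Every planar graph $G$ with maximum degree $\Delta\ge8$ satisfies $\chi(G^2)\le\lfloor3\Delta/2\rfloor+1$.
\end{conjecture}

The bound is attained by taking Shannon's triangle and subdividing all its edges but one. Wegner also proposed bounds for $3\le\Delta\le7$; for the case $\Delta=3$ see Thomassen \cite{T}.

A series of papers has lowered the leading coefficient in the general upper bound. Van den Heuvel and McGuinness \cite{HM} obtained $2\Delta+25$, Agnarsson and Halld\'orsson \cite{AH} obtained $9\Delta/5+O(1)$, and Molloy and Salavatipour \cite{MS} obtained $\lceil5\Delta/3\rceil+78$. Havet, van den Heuvel, McDiarmid, and Reed \cite{HHMR} reached $(3/2+o(1))\Delta$, even for list colorings, and Amini, Esperet, and van den Heuvel \cite{AEH} extended this to a wider family of coloring problems on surfaces. Cranston \cite{C} proved the conjectured bound for the clique number of $G^2$ when $\Delta\ge36$, by showing that each large maximal clique is determined by three vertices. To our knowledge, Conjecture \ref{Weg} itself had not been established for any value of $\Delta\ge8$.

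We establish it for all but finitely many values, and in a larger class. Recall that a graph embedded in a surface of Euler genus $g$ has no $K_{3,2g+3}$ minor.

\begin{theorem}\label{ThmWeg}
For each $t\ge3$ there is an integer $\Delta_0$ such that every graph $G$ with no $K_{3,t}$ minor and with maximum degree $\Delta\ge\Delta_0$ satisfies $\chi(G^2)\le\lfloor3\Delta/2\rfloor+1$.
\end{theorem}

Our proof also gives a counterpart of the Goldberg-Andersen bound and an approximate counterpart of Theorem \ref{GS}. We write $\omega$ for the clique number and $\chi_f$ for the fractional chromatic number.

\begin{theorem}\label{ThmSq}
For each $t\ge3$ there is a constant $C$ such that every graph $G$ with no $K_{3,t}$ minor and with maximum degree $\Delta\ge1$ satisfies
\begin{itemize}
\item[(i)] $\chi(G^2)\le\max\{\frac54\Delta+C\Delta^{2/3},\ \omega(G^2)\}$; and
\item[(ii)] $\chi(G^2)\le\chi_f(G^2)+C\Delta^{2/3}$.
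\end{itemize}
\end{theorem}

A vertex-coloring of an embedded graph is {\em cyclic} if the vertices incident with any one face have distinct colors. Let $\Delta^*$ be the largest number of vertices incident with a face. The following conjecture is due to Borodin \cite{B}.

\begin{conjecture}\label{Bor}
Every plane graph with $\Delta^*\ge3$ has a cyclic coloring with $\lfloor3\Delta^*/2\rfloor$ colors.
\end{conjecture}

The case $\Delta^*=3$ is the Four Color Theorem. Borodin \cite{B} settled $\Delta^*=4$, and Hebdige and Kr\'al' \cite{HK} settled $\Delta^*=6$. General bounds include $\lceil5\Delta^*/3\rceil$, by Sanders and Zhao \cite{SZ}, and $(3/2+o(1))\Delta^*$, from \cite{AEH}.

\begin{theorem}\label{ThmBor}
For each surface there is an integer $\Delta_0$ such that every graph embedded in that surface with $\Delta^*\ge\Delta_0$ has a cyclic coloring with $\lfloor3\Delta^*/2\rfloor$ colors.
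\end{theorem}

We add three comments on the scope of these results.

First, the coefficient $5/4$ in Theorem \ref{ThmSq}(i) cannot be lowered, even for planar graphs. For even $\Delta\ge4$, replace each edge of a $5$-cycle by $\Delta/2$ paths of length two. Then $\omega(G^2)=\Delta+1$. A color can appear on at most two of the $5\Delta/2$ middle vertices, so $\chi(G^2)\ge5\Delta/4$.

Second, whenever $\chi(G^2)>\frac54\Delta+C\Delta^{2/3}$, our proof gives a formula for it. It equals the largest number of vertices lying in at least two of the closed neighborhoods of three distinct vertices. In this range it can therefore be computed by inspecting all triples.

Third, our constants are large. Conjectures \ref{Weg} and \ref{Bor} are not settled here below the thresholds $\Delta_0$, and we do not treat their list versions.

The idea of reducing these problems to edge-coloring a multigraph comes from \cite{HHMR,AEH}. Those papers extend a partial coloring by adapting Kahn's probabilistic method for list edge-coloring \cite{K}, which costs $o(\Delta)$ additional colors. We instead split the whole problem into about $\Delta^{1/3}$ parts with disjoint palettes. A greedy choice of the parts separates all conflicts that a multigraph cannot express, so Theorem \ref{GS} applies to each part. Dense triples of vertices are shrunk beforehand and filled in afterwards by Hall's theorem, with no loss of colors.

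Section 2 translates our theorems into the language of hypergraphs and collects facts on graphs with no $K_{3,t}$ minor. Section 3 constructs an order of the hyperedges. Section 4 uses this order to build the parts, and Section 5 colors them.

\section{Preliminaries}

\subsection{Terminology and Notation}

Graphs are finite and simple. Multigraphs may have parallel edges but no loops. We use $N[v]$ for the set consisting of a vertex $v$ and its neighbors.

A {\em hypergraph} $H=(V,E)$ has a finite family $E$ of nonempty subsets of $V$, called {\em hyperedges}; repetitions are allowed. The {\em degree} of a vertex is the number of hyperedges containing it, and $\Delta(H)$ is the maximum degree. Let $\chi'(H)$ and $\chi^*(H)$ be the chromatic number and the fractional chromatic number of the graph on $E$ in which intersecting hyperedges are adjacent.

A {\em triple} is a set of three vertices. For a triple $U$, put
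\[E(U)=\{e\in E:\ |e\cap U|\ge2\}.\]
Let $\Gamma_3(H)$ be the maximum of $|E(U)|$ over all triples, or $0$ if there is none. The members of $E(U)$ pairwise intersect, so $\chi'(H)\ge\Gamma_3(H)$.

Throughout, $t\ge3$ is fixed, and the constants hidden in $O(\cdot)$ depend only on $t$.

\subsection{Hypergraphs with Hosts}

\begin{definition}\label{host}
{\rm A graph $G$ on $V$ is a {\em host} of $H=(V,E)$ if there is an injection $r:E\to V$ such that $r(e)\in e\subseteq N[r(e)]$ for every $e\in E$. We call $r(e)$ the {\em root} of $e$.}
\end{definition}

All our results follow from the next statement.

\begin{theorem}\label{main}
There is a constant $C=C(t)$ with the following property. Let $H$ be a hypergraph that has a host with no $K_{3,t}$ minor, and let $D\ge\Delta(H)$ be a positive integer. Then
\begin{itemize}
\item[(i)] $\chi'(H)\le\max\{\frac54D+CD^{2/3},\ \Gamma_3(H)\}$; and
\item[(ii)] $\chi'(H)\le\chi^*(H)+CD^{2/3}$.
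\end{itemize}
\end{theorem}

{\bf Proof of Theorems \ref{ThmWeg} and \ref{ThmSq}.} Let $H$ have a hyperedge $N[y]$, with root $y$, for each $y\in V(G)$. Then $G$ is a host of $H$ and $\Delta(H)=\Delta+1$. Two hyperedges intersect exactly when their roots are adjacent in $G^2$. Hence $\chi'(H)=\chi(G^2)$, $\chi^*(H)=\chi_f(G^2)$, and $\Gamma_3(H)\le\omega(G^2)$. Theorem \ref{ThmSq} follows from Theorem \ref{main} after enlarging $C$.

Let $U$ be a triple. The graph $G[U]$ has a vertex $y$ of even degree, and then $|N[y]\cap U|$ is $1$ or $3$. Therefore
\[2|E(U)|+1\le\sum_{e\in E}|e\cap U|\le3(\Delta+1).\]
So $\Gamma_3(H)\le\lfloor3\Delta/2\rfloor+1$, and Theorem \ref{main}(i) gives Theorem \ref{ThmWeg}. \qed

\medskip
{\bf Proof of Theorem \ref{ThmBor}.} Let $G$ be the bipartite incidence graph of the vertices and faces of the embedded graph. It embeds in the same surface, so it has no $K_{3,t}$ minor for some $t$ depending only on the surface. For each vertex $y$ of the embedded graph, form a hyperedge with root $y$, consisting of $y$ and the faces incident with $y$. The resulting hypergraph $H$ has host $G$, and its edge-colorings are the cyclic colorings. Since $\Delta(H)\le\Delta^*$ and $2\Gamma_3(H)\le3\Delta^*$, Theorem \ref{main}(i) applies. \qed

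\subsection{Graphs with No $K_{3,t}$ Minor}

We use two known results on graphs excluding a fixed minor. The first is due to Mader \cite{M}.

\medskip
{\bf (2.1)} There is a positive integer $d=d(t)$ such that every $n$-vertex graph with no $K_{3,t}$ minor has at most $dn$ edges.
\medskip

Given a linear order on the vertices of a graph, say that $x$ is {\em reachable} from $y$ if some path of length at most four from $y$ to $x$ has $x$ as its smallest vertex. We allow $x=y$. The second result is the boundedness of the weak $4$-coloring number; see Kierstead and Yang \cite{KY} and van den Heuvel et al.\ \cite{HOQRS}.

\medskip
{\bf (2.2)} There is a positive integer $\rho=\rho(t)$ such that every graph with no $K_{3,t}$ minor has a vertex order in which at most $\rho$ vertices are reachable from any one vertex.
\medskip

Put $\kappa=d+2d^2t$. The next lemma is a standard contraction argument; compare Ossona de Mendez, Oum, and Wood \cite{OOW}.

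\begin{lemma}\label{three}
Let $G$ have no $K_{3,t}$ minor and let $Z\subseteq V(G)$. Then at most $\kappa|Z|$ vertices outside $Z$ have three or more neighbors in $Z$.
\end{lemma}

{\bf Proof.} Let $B$ be the set of these vertices. Take a maximal subset $B_0\subseteq B$ such that each of its members can be assigned a pair of its neighbors in $Z$, with all the pairs distinct. These pairs are the edges of a graph $J$ on $Z$, and $J$ is a minor of $G$. By (2.1), $|B_0|\le d|Z|$. Also, every nonempty subgraph of $J$ has a vertex of degree at most $2d$, so $J$ has at most $2d^2|Z|$ triangles.

By maximality, the neighbors in $Z$ of any vertex of $B-B_0$ form a clique of $J$, and so include a triangle. Any three vertices have fewer than $t$ common neighbors in $G$. Thus $|B-B_0|\le2d^2t|Z|$. \qed

\medskip
Call a vertex $y\notin Z$ {\em sheltered} with respect to $Z$ if it has two distinct neighbors $u,v\in Z$ such that $G-\{u,v\}$ contains no path of length at most five from $y$ to $Z-\{u,v\}$. In that case $u$ and $v$ are the only neighbors of $y$ in $Z$.

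\begin{lemma}\label{shelter}
Let $G$ have no $K_{3,t}$ minor and let $Z\subseteq V(G)$. Among the vertices outside $Z$ with at least two neighbors in $Z$, at most $40\kappa|Z|$ are not sheltered.
\end{lemma}

{\bf Proof.} Let $B$ be the set of those that are not sheltered. For each $y\in B$, choose distinct neighbors $u_y,v_y\in Z$. Choose also a path of length at most five from $y$ to a vertex $x_y\in Z-\{u_y,v_y\}$ that meets $Z$ only in $x_y$.

Put each vertex of $Z$ into $Z_1$ or $Z_2$, independently and uniformly at random. With probability $1/8$ we have $u_y,v_y\in Z_1$ and $x_y\in Z_2$, and then the distance from $y$ to $Z_2$ in $G-Z_1$ lies between one and five. So we may fix $Z_1$, $Z_2$, an integer $j\ge1$, and a set $B'\subseteq B$ with $|B'|\ge|B|/40$, such that each member of $B'$ has two neighbors in $Z_1$ and has distance exactly $j$ from $Z_2$ in $G-Z_1$.

Take a breadth-first forest of $G-Z_1$ rooted at $Z_2$, and contract every vertex of depth less than $j$ into its root. In the resulting minor of $G$, each member of $B'$ is still outside $Z$ and has at least three neighbors in $Z$. By Lemma \ref{three}, $|B'|\le\kappa|Z|$. \qed

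\section{Dense Triples and Elimination Orders}

From now on $H=(V,E)$ and $D$ are as in Theorem \ref{main}, and $G$ is a host of $H$ with no $K_{3,t}$ minor. We assume that $D$ is sufficiently large in terms of $t$. This loses nothing, since a smaller $D$ can be replaced by a large constant at the price of enlarging $C$.

If a hyperedge contains three given vertices, then its root is one of them or is a common neighbor of all three. Roots are distinct, so

\medskip
{\bf (3.1)} any three vertices lie together in at most $t+2$ hyperedges.
\medskip

Call a triple $U$ {\em dense} if $|E(U)|>\frac54D+t+2$.

\begin{lemma}\label{dense}
Let $U$ be a dense triple. Then the following statements hold:
\begin{itemize}
\item[(i)] fewer than $D/2$ hyperedges meet $U$ in exactly one vertex;
\item[(ii)] any two vertices of $U$ have more than $\rho+2$ common neighbors in $G$; and
\item[(iii)] $U$ is disjoint from every other dense triple.
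\end{itemize}
\end{lemma}

{\bf Proof.} Write $U=\{u,v,w\}$.

(i) Summing the three degrees shows that there are at most $3D-2|E(U)|<D/2$ such hyperedges.

(ii) At least $|E(U)|-D>D/4$ members of $E(U)$ avoid $w$, and these contain $u$ and $v$. All but at most two of their roots are common neighbors of $u$ and $v$. As $D$ is large, (ii) follows.

(iii) Let $U'\ne U$ be dense. Suppose first that $U\cap U'=\{u\}$. At least $2|E(U)|-2D>D/2+2(t+2)$ members of $E(U)$ contain $u$, and the same lower bound $D/2+2(t+2)$ is exceeded for $U'$. A hyperedge counted both times contains $u$, a vertex of $U-\{u\}$, and a vertex of $U'-\{u\}$. By (3.1) there are at most $4(t+2)$ of these. So $u$ has degree more than $D$, a contradiction.

Suppose next that $U'=\{u,v,w'\}$. Each member of $E(U)\cup E(U')$ contains $u$ or $v$. A member of $E(U)\cap E(U')$ contains both, unless it contains $w$, $w'$, and one of $u,v$. By (3.1), the degrees of $u$ and $v$ sum to at least $|E(U)|+|E(U')|-2(t+2)>2D$, again a contradiction. \qed

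\medskip
Fix a family $\UU$ of dense triples. We shall take all dense triples for Theorem \ref{main}(i), and none for Theorem \ref{main}(ii). The {\em blocks} are the members of $\UU$ and the singletons $\{x\}$ with $x$ in no member of $\UU$. By Lemma \ref{dense}(iii), the blocks partition $V$.

Choose an integer $b\ge12d+6$, and then an integer $c\ge b$, both depending only on $t$, so that

\medskip
{\bf (3.2)} \quad $\displaystyle\frac{36d(2+\kappa)}{b}+\frac{2\rho(b+1)}{c}<\frac1{1+40\kappa}$.

\begin{definition}\label{types}
{\rm Let $F\subseteq E$ and $e\in F$. A triple $U\in\UU$ is {\em active} in $F$ if $|E(U)\cap F|>b$.
\begin{itemize}
\item We call $e$ {\em light} in $F$ if two conditions hold. First, $e\notin E(U)$ for every active $U$. Second, one or two of the blocks met by $e$ can be designated as its {\em main blocks}, so that the union of the other blocks met by $e$ is met by at most $c$ members of $F$.
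\item We call $e$ {\em clean} in $F$ if there is an active triple $U$, with $e\cap U=\{u,v\}$ for two distinct vertices $u,v$, such that each block $X\ne U$ met by $e$ is met by at most $b$ members of $F$, each of which contains $u$ or $v$. We call $U$ the {\em home} of $e$ and $uv$ its {\em side}. The home is the only main block of $e$.
\end{itemize}}
\end{definition}

Thus a light hyperedge behaves like an edge of a multigraph on the blocks, apart from a bounded number of conflicts. A clean hyperedge behaves exactly like an edge inside its home.

\begin{lemma}\label{elim}
Every nonempty $F\subseteq E$ has a member that is light or clean in $F$.
\end{lemma}

{\bf Proof.} Call a block {\em big} if more than $b$ members of $F$ meet it, and {\em small} otherwise. Active triples are big. Let $Z_0$ be the union of the big blocks.

\medskip
(1) $|Z_0|\le36d|F|/b$.
\medskip

To see this, choose from each big block a vertex lying in more than $b/3$ members of $F$, and let $W$ be the set of chosen vertices. Each of them has more than $b/3-1$ neighbors in $r(F)$. Applying (2.1) to $G[W\cup r(F)]$ gives
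\[|W|(b/3-1)/2\le d(|W|+|F|).\]
Since $b\ge12d+6$, we get $|W|\le12d|F|/b$, and (1) follows.

Let $F_1$ consist of the members of $F$ that meet at least three big blocks. The root of such a member lies in $Z_0$ or has at least three neighbors in $Z_0$. By Lemma \ref{three},

\medskip
(2) $|F_1|\le(1+\kappa)|Z_0|$.
\medskip

Let $J$ be the graph on $F$ in which two hyperedges are adjacent if they meet a common small block.

\medskip
(3) $J$ has at most $\rho(b+1)|F|$ edges.
\medskip

Order $V$ as in (2.2). Let $e$ and $f$ meet a small block $X$, and pick $x\in e\cap X$ and $x'\in f\cap X$. If $x=x'$, consider the sequence $r(e),x,r(f)$. If $x\ne x'$, then $X$ is a dense triple. At most $\rho$ neighbors of $x$ are smaller than $x$, so by Lemma \ref{dense}(ii) some common neighbor $z$ of $x$ and $x'$ is larger than $x$. In this case consider the sequence $r(e),x,z,x',r(f)$.

After merging equal consecutive terms, either sequence is a walk in $G$ of length at most four. Its smallest vertex $p$ is reachable from both $r(e)$ and $r(f)$, and $p\in\{r(e),r(f)\}\cup X$. Direct the edge $ef$ of $J$ towards $e$ if $p=r(e)$, and towards $f$ otherwise. Then the head of each edge either has as its root a vertex reachable from the root of the tail, or meets a small block containing such a vertex. So all out-degrees are at most $\rho(b+1)$, proving (3).

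Let $F_2$ consist of the members of $F$ with degree at least $c$ in $J$, and put $Z=Z_0\cup r(F_1\cup F_2)$. By (3), $|F_2|\le2\rho(b+1)|F|/c$. Together with (1), (2), and (3.2), this yields

\medskip
(4) $|F|-|Z|>40\kappa|Z|$.
\medskip

Suppose that $F$ has no light member. We claim that

\medskip
(5) each $e\in F$ with $r(e)\notin Z$ belongs to $E(U)$ for some active $U$; in particular, $r(e)$ has two neighbors in $e\cap Z$.
\medskip

Indeed, $e\notin F_1\cup F_2$. Designate as main blocks the big blocks met by $e$, or any one block met by $e$ if it meets no big block. The other blocks met by $e$ are small. Within $F$ they are met only by $e$ and its fewer than $c$ neighbors in $J$. Since $e$ is not light, (5) holds.

By (4), (5), and Lemma \ref{shelter}, some $e\in F$ has a sheltered root $y\notin Z$. Let $u,v$ be the two neighbors of $y$ in $Z$, and let $U$ be given by (5). Then $e\cap Z=e\cap U=\{u,v\}$. We show that $e$ is clean with home $U$.

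Let $X\ne U$ be a block containing a vertex $x\in e$. Then $x\notin Z$, so $X$ is small. Let $f\in F$ contain a vertex $x'\in X$. If $r(f)\in\{u,v\}$, then $f$ contains $u$ or $v$, as required.

So assume $r(f)\notin\{u,v\}$. By Lemma \ref{dense}(ii), $x$ and $x'$ are equal or have a common neighbor outside $\{u,v\}$. Hence $G-\{u,v\}$ has a walk of length at most four from $y$ to $r(f)$. Since $y$ is sheltered, $r(f)\notin Z$, and $r(f)$ has no neighbor in $Z-\{u,v\}$. Now (5) shows that $f$ contains both $u$ and $v$. Thus $e$ is clean. \qed

\medskip
Apply Lemma \ref{elim} repeatedly, starting with $F=E$ and deleting one hyperedge at a time. Reversing the order of deletion, we obtain an order $e_1,e_2,\ldots$ of $E$ in which each $e_j$ is light or clean in $\{e_1,\ldots,e_j\}$. Hereafter the words light, clean, main block, home, and side refer to this initial segment, with all choices fixed. A block that is met by $e$ but is not a main block of $e$ is called {\em secondary} for $e$.

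If $X$ is secondary for $e$, then $e$ is among the first $c$ hyperedges meeting $X$. Hence

\medskip
{\bf (3.3)} each block is secondary for at most $c$ hyperedges.
\medskip

For $U\in\UU$, let $K(U)$ be the set of clean hyperedges with home $U$. Let $R(U)$ be the set of all other hyperedges meeting $U$, and let $S(U)=E(U)-K(U)$. So $S(U)\subseteq R(U)$.

\medskip
{\bf (3.4)} $S(U)$ consists of the first $b$ members of $E(U)$. Consequently $|R(U)|\le D/2+b$.
\medskip

To see this, let $e_j\in E(U)$. If $e_j$ is among the first $b$ members, then $U$ is not active in $\{e_1,\ldots,e_j\}$, so $e_j\notin K(U)$. Otherwise $U$ is active there, so $e_j$ is neither light nor clean with another home. The bound on $|R(U)|$ follows from Lemma \ref{dense}(i).

\medskip
{\bf (3.5)} Every clean member of $R(U)$ precedes all members of $K(U)$.
\medskip

Indeed, such a member is among the first $b$ hyperedges meeting $U$, and by (3.4) no member of $K(U)$ is.

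Finally, let $e$ be light. A {\em rival} of $e$ is an earlier hyperedge $f$ such that some block is met by both $e$ and $f$ and is secondary for at least one of them. The secondary blocks of $e$ account for at most $c$ rivals in total. By (3.3), each main block of $e$ accounts for at most $c$ more. So

\medskip
{\bf (3.6)} each light hyperedge has at most $3c$ rivals.

\section{Balanced Partitions}

Put $q=\lceil D^{1/3}\rceil$ and $s=q+3c$. In this section we partition $E$ into $s$ parts. Each part will receive roughly a $1/q$ share of the hyperedges at every vertex and on every pair, and no light hyperedge will share a part with a rival.

For each light hyperedge $e$ and each main block $X$ of $e$, choose one vertex of $e\cap X$. The one or two chosen vertices are the {\em ends} of $e$. Let $n(x)$ be the number of light hyperedges having $x$ as an end, and let $n(x,y)$ be the number with ends $x$ and $y$. For $U\in\UU$ and distinct $u,v\in U$, let $m(uv)$ be the number of members of $K(U)$ with side $uv$.

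Let $Q$ be the graph on $V$ in which $x$ and $y$ are adjacent if $n(x,y)>0$.

\medskip
{\bf (4.1)} For every $W\subseteq V$, the graph $Q[W]$ has at most $(d+1)|W|$ edges.
\medskip

To see this, choose for each edge of $Q[W]$ a light hyperedge with those two ends. The chosen hyperedges have distinct roots, at most $|W|$ of which lie in $W$. Each remaining root is adjacent in $G$ to both corresponding ends. So the remaining edges of $Q[W]$ form a minor of $G$, and (2.1) applies.

By repeatedly deleting a vertex of minimum degree, we can therefore orient $Q$ with all out-degrees at most $2d+2$. We now divide the light hyperedges into {\em groups}.
\begin{itemize}
\item For each edge of $Q$ directed from $x$ to $y$, divide the light hyperedges with ends $x$ and $y$ into groups of size $q$ and a remainder of size less than $q$. Put the remainder into the {\em pool} of $y$.
\item Put each light hyperedge with only one end into the pool of that end.
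\item Divide each pool into groups of size $q$ and at most one smaller group.
\end{itemize}

Let $k$ be any integer with $k\ge\max\{D,\Gamma_3(H)\}$. Write $k=k_1+\cdots+k_s$, where each $k_i$ is $\lfloor k/s\rfloor$ or $\lceil k/s\rceil$. We have $qk_i\le k-3ck/s+q$, and $k/s\ge D/s\ge q+b$ because $D$ is large. Hence

\medskip
{\bf (4.2)} $k_i\ge b$ and $qk_i\le k-b$ for all $i$.

\bigskip
\noindent{\bf Algorithm 4.1}

\smallskip
\noindent Start with empty parts $E_1,\ldots,E_s$, and scan the hyperedges $e$ in the order of Section 3.
\begin{itemize}
\item If $e$ is light, put it into a part that contains no rival of $e$ and no other member of its group.
\item If $e$ is the first member of $K(U)$ for some $U\in\UU$, distribute all of $K(U)$ at once. Do so in such a way that, for each $i$, we have $|E(U)\cap E_i|\le k_i$, and $E_i$ receives at most $m(uv)/q+1$ members of $K(U)$ with any given side $uv$.
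\item Otherwise $e$ has already been placed; do nothing.
\end{itemize}

\begin{lemma}\label{parts}
Algorithm 4.1 can be carried out, and each resulting part $E_i$ has the following properties:
\begin{itemize}
\item[(i)] no light member of $E_i$ has a rival in $E_i$;
\item[(ii)] at most $n(x)/q+O(q)$ light members of $E_i$ have a given vertex $x$ as an end;
\item[(iii)] at most $n(x,y)/q+q$ light members of $E_i$ have two given vertices $x,y$ as their ends; and
\item[(iv)] for each $U\in\UU$, we have $|E(U)\cap E_i|\le k_i$, and at most $m(uv)/q+1$ members of $K(U)\cap E_i$ have a given side $uv$.
\end{itemize}
\end{lemma}

{\bf Proof.} When a hyperedge is scanned, all earlier ones have been placed. By (3.6), at most $3c+q-1<s$ parts are forbidden for a light hyperedge. So the first step is always possible.

Consider the second step. By (3.4), the $b$ members of $S(U)$ have been placed. Put $a_i=k_i-|S(U)\cap E_i|$. By (4.2), $a_i\ge0$. Moreover,
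\[\sum_i a_i=k-b\ge|E(U)|-b=|K(U)|.\]
Form the matrix with a row for each of the three sides $uv$, a column for each $i$, and entries $m(uv)a_i/(k-b)$. Its row sums are the integers $m(uv)$, and its $i$th column sum is at most the integer $a_i$. By (4.2), each entry in row $uv$ is at most $m(uv)/q$. By the integrality of network flows, the entries can be rounded up or down so that the row sums are unchanged and the $i$th column sum is still at most $a_i$. The rounded matrix gives the required distribution.

Properties (i) and (iv) hold by construction. Also, $E_i$ contains at most one member of each group, which gives (iii). For (ii), consider the light hyperedges with end $x$. At most $(2d+2)q$ of them lie in pools of other vertices. The rest form at most $n(x)/q$ groups of size $q$ and at most one smaller group. This proves (ii). \qed

\section{Coloring the Parts}

Let $M$ be the following multigraph. Its vertices include the blocks, and it has one edge for each light hyperedge $e$. If $e$ has two main blocks, this edge joins them. If $e$ has only one, the edge joins it to a new vertex of degree one. Let $M_i$ be the spanning subgraph of $M$ formed by the light members of $E_i$.

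\subsection{Proof of Theorem \ref{main}(i)}

Let $\UU$ consist of all dense triples. Let $A=A(t)$ be a sufficiently large constant, and put
\[k=\max\left\{\Gamma_3(H),\ s\left\lceil\frac{5D}{4q}+Aq\right\rceil\right\}.\]
The second term is $\frac54D+O(D/q+q^2)=\frac54D+O(D^{2/3})$. So it suffices to color $H$ with $k$ colors.

Run Algorithm 4.1 with this $k$, and divide the colors into disjoint palettes $P_1,\ldots,P_s$ with $|P_i|=k_i$. The members of $E_i$ will take their colors from $P_i$. The constants hidden in Lemma \ref{parts} do not depend on $k$, and those in the estimates below do not depend on $A$. We may therefore choose $A$ so that each bound of the form $5D/(4q)+O(q)$ or $D/q+O(q)$ obtained below is at most $k_i$.

\medskip
(1) $\chi'(M_i)\le k_i$ for each $i$.
\medskip

By Lemma \ref{parts}(ii), a singleton block has degree at most $D/q+O(q)$ in $M_i$. A light hyperedge with an end in $U\in\UU$ belongs to $R(U)$ and has only one end in $U$. So by (3.4), the degree of $U$ in $M_i$ is at most $D/(2q)+O(q)$.

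Let $W$ be a set of vertices of $M_i$ of odd size at least three. We bound $2|E(M_i[W])|/(|W|-1)$ in three cases.
\begin{itemize}
\item If $|W|\ge5$, it is at most $\frac54\Delta(M_i)\le5D/(4q)+O(q)$.
\item If $|W|=3$ and $W$ contains a member of $\UU$ or a new vertex, then the degrees in $W$ sum to at most $5D/(2q)+O(q)$. So it is at most $5D/(4q)+O(q)$.
\item If $W$ consists of three singleton blocks, then the corresponding triple is not dense. By Lemma \ref{parts}(iii), it is at most $(\frac54D+t+2)/q+3q$.
\end{itemize}
Thus $\Gamma(M_i)\le5D/(4q)+O(q)$, and Theorem \ref{GS} gives (1). (The Goldberg-Andersen bound would also suffice at this point.)

Color the light members of each $E_i$ according to a proper edge-coloring of $M_i$ with palette $P_i$. Then process the triples $U\in\UU$ one at a time, in the order of the first members of the sets $K(U)$. To {\em process} $U$ is to color the members of $K(U)$, each from the palette of its part, so that

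\medskip
(2) the members of $K(U)$ have distinct colors, and a member with side $uv$ has a color different from that of every member of $R(U)$ containing $u$ or $v$.
\medskip

By (3.5), the home of any clean member of $R(U)$ is processed before $U$. So all of $R(U)$ is colored when the turn of $U$ comes. Before showing that (2) can be achieved, we verify that the following holds initially and after each triple has been processed.

\medskip
(3) Suppose two distinct hyperedges have the same color and meet a common block $X$. Then $X$ is the home of one of them, and they have no common vertex in $X$.
\medskip

Let the hyperedges be $e$ and $f$, with $f$ earlier than $e$. They lie in the same part. If $X$ is the home of one of them, then $X$ has been processed, and (2) shows that they have no common vertex in $X$. So suppose that $X$ is the home of neither.

If $e$ is light, then $f$ is not a rival of $e$, by Lemma \ref{parts}(i). Hence $X$ is a main block of both. Since $X$ is not the home of $f$, the hyperedge $f$ is light too. Then $e$ and $f$ are adjacent edges of some $M_i$, a contradiction.

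If $e$ is clean, with home $U\ne X$ and side $uv$, then $f$ contains $u$ or $v$ by Definition \ref{types}. So $f\in K(U)\cup R(U)$, and (2) for $U$ gives $e$ and $f$ different colors. This contradiction proves (3).

\medskip
(4) Each $U\in\UU$ can be processed when its turn comes.
\medskip

Write $U=\{u,v,w\}$. By (3), the members of $R(U)$ have distinct colors. The palettes are disjoint, so we may treat each $i$ separately. Put $R_i=R(U)\cap E_i$, and let $m_i(uv)$ be the number of members of $K(U)\cap E_i$ with side $uv$. Say that a color of $P_i$ is {\em blocked} for the side $uv$ if it appears on a member of $R_i$ containing $u$ or $v$.

Members of $K(U)\cap E_i$ with the same side have the same permitted colors. By Hall's theorem, it is therefore enough to check the following for each nonempty set of sides: the number of members of $K(U)\cap E_i$ with these sides, plus the number of colors blocked for all of these sides, is at most $k_i$.

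A member of $R(U)$ containing $u$ either has $U$ as a secondary block, or belongs to $S(U)$, or is light with end $u$. By (3.3), (3.4), and Lemma \ref{parts}(ii), at most $n(u)/q+O(q)$ members of $R_i$ contain $u$. Counting the hyperedges containing $u$ also gives
\[n(u)+m(uv)+m(uw)\le D.\tag{5}\]
The same statements hold for $v$ and $w$. By symmetry there are three cases.

\medskip
{\bf Case 1.} The set consists of the side $uv$. Adding (5) for $u$ and for $v$ gives
\[n(u)+n(v)+m(uv)\le2D-|K(U)|\le\tfrac34D+b\le D.\]
By Lemma \ref{parts}(iv), the quantity to be bounded is at most $(m(uv)+n(u)+n(v))/q+O(q)\le D/q+O(q)$, and so at most $k_i$.

\medskip
{\bf Case 2.} The set consists of $uv$ and $uw$. A color blocked for both appears on exactly one member of $R_i$. That member contains $u$, or else contains both $v$ and $w$ and so lies in $S(U)$. By (5) and Lemma \ref{parts}(iv), the quantity is at most
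\[m_i(uv)+m_i(uw)+n(u)/q+O(q)+b\le D/q+O(q),\]
and so at most $k_i$.

\medskip
{\bf Case 3.} The set consists of all three sides. A color blocked for all of them appears on exactly one member of $R_i$. That member meets every pair in $U$, so it lies in $S(U)$. The quantity is at most
\[|K(U)\cap E_i|+|S(U)\cap E_i|=|E(U)\cap E_i|\le k_i,\]
by Lemma \ref{parts}(iv).

\medskip
This proves (4). Once all triples have been processed, every hyperedge is colored. Two hyperedges with a common vertex have that vertex in common inside some block, so by (3) their colors differ. Hence $\chi'(H)\le k$. \qed

\subsection{Proof of Theorem \ref{main}(ii)}

Take $\UU=\emptyset$. Then all blocks are singletons and all hyperedges are light. Run Algorithm 4.1; the value of $k$ now plays no role. Put $\lambda=\max\{\Delta(M),\Gamma(M)\}$. This is a lower bound for the fractional chromatic index of $M$. Adjacent edges of $M$ come from intersecting hyperedges, so $\lambda\le\chi^*(H)$. Also $\lambda\le3D/2$, since $\Delta(M)\le D$.

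By Lemma \ref{parts}(ii), $\Delta(M_i)\le\lambda/q+O(q)$. Let $W$ be a set of vertices of $M$. At most $|W|$ edges of $M[W]$ are incident with new vertices. By (4.1) and Lemma \ref{parts}(iii),
\[|E(M_i[W])|\le|E(M[W])|/q+(d+1)q|W|+|W|.\]
Hence $\Gamma(M_i)\le\lambda/q+O(q)$, and Theorem \ref{GS} gives $\chi'(M_i)\le\lambda/q+O(q)$.

Color $M_1,\ldots,M_s$ optimally, with disjoint palettes. If two members of $E_i$ share a vertex $x$, then by Lemma \ref{parts}(i) the block $\{x\}$ is a main block of both, so they are adjacent in $M_i$. We have thus colored $H$ properly, and
\[\chi'(H)\le(q+3c)\bigl(\lambda/q+O(q)\bigr)=\lambda+O(D/q+q^2)\le\chi^*(H)+O(D^{2/3}).\]
This completes the proof of Theorem \ref{main}. \qed

\end{document}
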